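\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\ev{\operatorname{ev}}
\def\bir{\operatorname{Bir}}
\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\U{\mathcal{U}}
\def\dto{\dashrightarrow}
\newcommand{\up}[1]{{}^{*}\!{#1}}

\begin{document}

\title[The dynamical Mordell--Lang problem at very general points]{On the higher rank dynamical Mordell--Lang problem at very general points}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\phi_1,\dots,\phi_r$ be commuting dominant separable rational self-maps of a variety $X$, let $\alpha$ be a very general point, and let $V$ be a subvariety, which may depend on $\alpha$.
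The set of exponents for which $\phi_1^{n_1}\cdots\phi_r^{n_r}(\alpha)\in V$ is determined: it is a finite union of sets of the same kind for translations of commutative algebraic groups, and the groups that occur are identified.
This settles the higher rank Mordell--Lang question of Ghioca, Tucker and Zieve at very general points.
In particular, in characteristic zero, the exponents form a finite union of cosets as soon as one element of the semigroup is cohomologically hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Let $X$ be an irreducible variety over an algebraically closed field $k$, and let $\phi_1,\dots,\phi_r:X\dto X$ be commuting dominant rational maps.
We assume throughout that they are separable, which is automatic in characteristic zero.
For $n\in\NN^r$ write $\phi^n=\phi_1^{n_1}\circ\cdots\circ\phi_r^{n_r}$.
Given an algebraically closed field $\Omega\supseteq k$, a point $\alpha\in X(\Omega)$ whose orbit is defined, and a closed subset $V\subseteq X_\Omega$, the {\em return set} is
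$$R(\alpha,V):=\{n\in\NN^r:\phi^n(\alpha)\in V\}.$$

For translations of a complex semiabelian variety, the theorem of Faltings and Vojta~\cite{faltings,vojta} says that $R(\alpha,V)$ is the intersection of $\NN^r$ with a finite union of cosets of subgroups of $\ZZ^r$.
Ghioca, Tucker and Zieve~\cite{gtz11,gtz12} asked when the same is true of other commuting maps.
For $r=1$, in characteristic zero, the dynamical Mordell--Lang conjecture predicts that it always is, and this is known for \'etale endomorphisms~\cite{bgt}.

Higher rank is much less well understood.
There are positive answers for lines under coordinatewise polynomial maps~\cite{gtz12}, and in some cases for endomorphisms of semiabelian varieties~\cite{gtz11}.
But there are also counterexamples in~\cite{gtz11}, and Scanlon and Yasufuku~\cite{sy} showed that endomorphisms of tori already produce the solution sets of arbitrary exponential-polynomial equations over the algebraic integers.
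See~\cite{zhang} for recent related questions.
The $p$-adic method of~\cite{bgt}, where it applies, presents a return set as the set of integer points of a $p$-adic analytic variety, and this says little once $r>1$.

We solve the problem, for all $X$ and all $r$, when $\alpha$ is {\em generic}, meaning that it lies on no proper subvariety defined over $k$.
For complex dynamical systems one can take $k$ countable, so this covers every point outside a countable union of proper subvarieties.
No assumption is made on $V$.
In particular $V$ may be chosen after $\alpha$, so as to contain any part of the orbit.
The problem at generic points therefore contains the classical one, which is insensitive to the starting point.
It also contains counterexamples: for the standard translations of $\mathbb A^r$, the solution set in $\NN^r$ of any polynomial equation is a return set.

We will show that translations account for everything.
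To say which translations are relevant we first make the maps invertible.
Let $K_0=k(X)$ and $\sigma_i=\phi_i^*$, and let $K$ be the direct limit of $K_0$ under $\tau:=\sigma_1\cdots\sigma_r$.
Then $\ZZ^r$ acts on $K$ by automorphisms $\sigma^n$, and $K=\bigcup_{j\geq0}\tau^{-j}K_0$.
If the maps are birational then $K=K_0$.

\begin{definition}
\label{defn:factor}
Let $\Lambda\leq\ZZ^r$ be a subgroup whose fixed field $E:=K^\Lambda$ is algebraically closed in $K$.
Let $A$ be a connected commutative algebraic group over $\overline E$, and $\rho:\Lambda\to A(\overline E)$ a homomorphism with Zariski dense image.
We call $\rho$ a {\em translational factor} if there is a field $F$, with $E\cap K_0\subseteq F\subseteq K_0$ and $\sigma_iF\subseteq F$ for all $i$, such that
\begin{itemize}
\item the compositum $FE$ is $\Lambda$-stable, and
\item there is an $\overline E$-isomorphism $FE\otimes_E\overline E\cong\overline E(A)$ under which each $n\in\Lambda$ acts as translation by $\rho(n)$.
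\end{itemize}
A {\em translational set} is a subset of $\ZZ^r$ of the form $a+\rho^{-1}(W)$, where $a\in\ZZ^r$, $\rho$ is a translational factor, and $W\subseteq A$ is closed.
\end{definition}

Geometrically, $F$ is the function field of an equivariant image of $X$.
That image is fibred by the $\Lambda$-invariant functions, and $\Lambda$ acts on the fibres by translations.
Taking $A$ trivial, one sees from Lemma~\ref{fixed} below that every coset in $\ZZ^r$ is a finite union of translational sets.

\begin{remark}
Subgroups meeting $\NN^r$ trivially have to be allowed.
The maps $\phi_1(t,y)=(t^2,y^2)$ and $\phi_2(t,y)=(t^2,ty^2)$ of the complex plane commute.
The automorphism $\sigma_2\sigma_1^{-1}$ fixes $t$ and multiplies $y$ by $\sqrt t\in K$, so it gives a translational factor with $A=\mathbb G_m$.
\end{remark}

The following is Theorem~\ref{thm:main}.

\begin{theorem*}
If $\alpha$ is generic then every return set $R(\alpha,V)$ is the intersection of $\NN^r$ with a finite union of translational sets.
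Conversely, every translational set $a+\rho^{-1}(W)$ agrees on $\NN^r\cap(a+\Lambda)$ with some $R(\alpha,V)$.
\end{theorem*}

So at generic points the question of Ghioca, Tucker and Zieve has a positive answer exactly when it does for the translational sets.
In characteristic zero, by Faltings and Vojta, the only possible obstruction is an additive subgroup in a translational factor.
This can often be excluded using the dynamical degrees $\lambda_0,\dots,\lambda_{\dim X}$.
Recall that a map is {\em cohomologically hyperbolic} if one of these is strictly larger than all the others.
Polarised endomorphisms and H\'enon maps are examples.
We prove in Corollary~\ref{hyperbolic}:

\begin{corA}
Suppose $\operatorname{char}k=0$ and $\phi^m$ is cohomologically hyperbolic for some $m\in\NN^r$.
If $\alpha$ is generic then every $R(\alpha,V)$ is the intersection of $\NN^r$ with a finite union of cosets of subgroups of $\ZZ^r$.
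\end{corA}

In characteristic $p$ the Theorem has content already for one map: it reduces the problem at generic points to maps of bounded degree, which are treated by Xie and Yang~\cite{xy}.
It is conjectured in~\cite[Conjecture~1.2]{lyap} that a dense orbit of a dominant endomorphism meets each proper subvariety finitely often, provided at most one of the ratios $\lambda_i/\lambda_{i-1}$ is a rational power of $p$.
Corollary~\ref{rankone} proves this for separable maps at generic points, under a weaker hypothesis:

\begin{corB}
In any characteristic, suppose $r=1$, the map $\phi$ has no nonconstant invariant rational function, and $\lambda_i(\phi)=\lambda_{i-1}(\phi)$ for at most one $i$.
If $\alpha$ is generic and $V\neq X_\Omega$ then $R(\alpha,V)$ is finite.
\end{corB}

We make no claim about points that are not generic.

Our method is algebraic, and several of its ingredients have appeared elsewhere.
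We pass to a limit $\gamma$ of the automorphisms $\sigma^n$ in an ultrapower, and study the algebraic relations between $K$ and $\gamma(K)$.
The main step shows that these come from a subfield on which $\gamma$ has bounded degree.
It encodes the relations in invariant subspaces of jet spaces, a device of Pillay and Ziegler~\cite{pz}; see~\cite{chatzidakis} for the related theory of canonical bases.
Expressing degree bounds by ultrapowers is familiar from van den Dries and Schmidt~\cite{vdds}.
Finally, Weil's theorem turns the bounded subfield into an algebraic group.
For a single map, such a passage from a subfield of bounded complexity to a translational image is carried out by Bell, Moosa and Satriano~\cite{bms}, whose term ``translational'' we have adopted.

Section~\ref{sect:tf} collects facts about $K$ and gives a criterion for a commutative group to act by translations.
Section~\ref{sect:bf} constructs the bounded subfield and shows that it is a translational factor.
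The Theorem and its Corollaries are deduced in Section~\ref{sect:proof}.

\bigskip
\section{Translational factors}
\label{sect:tf}

\subsection{Stable subfields}
A field $k\subseteq F\subseteq K$ will be called {\em stable} if $\sigma^nF=F$ for all $n\in\ZZ^r$.

\begin{lemma}
\label{stable}
Suppose $F$ is stable and let $F_0=F\cap K_0$.
Then $F_0$ is finitely generated over $k$, $F=\bigcup_j\tau^{-j}F_0$, and $F/F_0$ is separable algebraic.
\end{lemma}

\begin{proof}
Only separability needs an argument, and it is enough to treat the finite extension $F_0/\tau F_0$.
Let $G$ be the algebraic closure of $F_0$ in $K_0$.
Any $b\in G$ is algebraic over $\tau G$, and $\tau G$ is algebraically closed in $\tau K_0$.
So the minimal polynomial of $b$ over $\tau K_0$, which is separable, has coefficients in $\tau G$.
Thus $G/\tau G$ is separable.
Computing the inseparable degree of $G/\tau F_0$ in two ways gives
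$$[G:F_0]_i\,[F_0:\tau F_0]_i=[\tau G:\tau F_0]_i=[G:F_0]_i,$$
so $[F_0:\tau F_0]_i=1$.
\end{proof}

\begin{lemma}
\label{fixed}
Every subgroup of $\ZZ^r$ has a subgroup $\Lambda$ of finite index such that $E=K^\Lambda$ is algebraically closed in $K$.
For such $\Lambda$, the field $E$ is stable, $K/E$ is regular, and every finite index subgroup of $\Lambda$ has fixed field $E$.
\end{lemma}

\begin{proof}
Given $\Lambda'\leq\ZZ^r$, let $E$ be the algebraic closure of $K^{\Lambda'}$ in $K$.
It is stable because $\ZZ^r$ is commutative.
The finitely many generators of $E\cap K_0$ have finite $\Lambda'$-orbits, so some $\Lambda$ of finite index fixes them.
By Lemma~\ref{stable}, $\Lambda$ fixes $E$.
Conversely, an element with finite $\Lambda'$-orbit is algebraic over $K^{\Lambda'}$, and so lies in $E$.
Regularity follows because a field is separable over the fixed field of any group of automorphisms.
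\end{proof}

We will repeatedly use the uniqueness of the reduced echelon basis of a subspace of $F^s$.
It shows that a subspace defined over two subfields is defined over their intersection, and that a subspace preserved by a group of automorphisms of $F$ is defined over the fixed field.
Here is a standard consequence.

\begin{lemma}
\label{artin}
Suppose a group $\Gamma$ acts on a field $F$ with fixed field $E$.
If $\sum_ja_jg(b_j)=0$ for all $g\in\Gamma$, then $\sum_ja_j\otimes b_j=0$ in $F\otimes_EF$.
\end{lemma}

\begin{proof}
We may take $b_1,\dots,b_s$ linearly independent over $E$.
The solutions $(a_j)\in F^s$ form a $\Gamma$-stable subspace, which is therefore spanned by vectors in $E^s$.
The equation with $g=1$ shows that any such vector is zero.
\end{proof}

\subsection{Recognising translations}
We use Weil's regularisation theorem~\cite{weil} in the following form.
{\em Let $Y$ be an irreducible projective variety over an algebraically closed field, and $\Gamma\leq\bir(Y)$ a subgroup whose graphs have bounded degree in $Y\times Y$.
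Then $\Gamma$ is birationally conjugate to a subgroup of an algebraic group acting faithfully on a variety.}
See~\cite[\S2]{cantat}, and the proof of~\cite[Proposition~3.7]{bms} regarding the ground field.

An {\em algebraic family} $(\psi_t)_{t\in T}$ in $\bir(Y)$ is a birational self-map of $T\times Y$ over $T$ which restricts to an isomorphism between two open sets, each meeting every fibre.
Products and inverses of algebraic families are algebraic families.

\begin{proposition}
\label{recognise}
Let $Y$ be an irreducible projective variety over an algebraically closed field, and $\Gamma\leq\bir(Y)$ a countable commutative subgroup.
Suppose $(\psi_t)_{t\in T}$ is an algebraic family with $T$ irreducible, and $S\subseteq T$ is a Zariski dense set of points such that
\begin{itemize}
\item[(i)] $\psi_s\in\Gamma$ for all $s\in S$, and
\item[(ii)] the graphs of the elements of $\langle\psi_s\psi_{s'}^{-1}:s,s'\in S\rangle$ have dense union in $Y\times Y$.
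\end{itemize}
Then $Y$ is birational to a connected commutative algebraic group on which a finite index subgroup of $\Gamma$ acts as a Zariski dense group of translations.
\end{proposition}

\begin{proof}
We first bound the degrees of the graphs of the elements of $\Gamma$.
For this we may assume that the ground field is uncountable.

For $m\geq1$ consider the family
$\theta_t=\psi_{t_1}\psi_{t_2}^{-1}\cdots\psi_{t_{2m-1}}\psi_{t_{2m}}^{-1}$
over $T^{2m}$, and let $Z_m\subseteq Y\times Y$ be the closure of the union of its graphs.
The $Z_m$ are irreducible and increase with $m$, and by (ii) their union is dense.
So we can fix $m$ with $Z_m=Y\times Y$.
By (i) and the density of $S$, every $\delta\in\Gamma$ commutes with the family $\psi$, and hence with $\theta$.

Choose $y_0\in Y$ very general.
Then $t\mapsto\theta_t(y_0)$ is dominant, every $\delta\in\Gamma$ is defined at $y_0$, and
$\delta(\theta_t(y_0))=\theta_t(\delta(y_0))$
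for general $t$.
Therefore the graph of $\delta$ is the closure of
$$\{(\theta_t(y_0),\theta_t(y)): t\in T^{2m}\text{ and both terms are defined}\}$$
for $y=\delta(y_0)$.
As $y$ varies in $Y$ these sets are the fibres of one constructible subset of $Y\times Y^2$.
So their closures have bounded degree.

By Weil's theorem we may now change the model so that $\Gamma$ is a Zariski dense subgroup of an algebraic group $G$ acting on $Y$.
Then $G$ is commutative, and by (ii) its identity component $G^\circ$ has a dense orbit.
This orbit is the quotient of $G^\circ$ by a scheme-theoretic stabiliser.
It is thus a connected commutative algebraic group, on which $\Gamma\cap G^\circ$ acts as required.
\end{proof}

\bigskip
\section{Bounded functions}
\label{sect:bf}

\noindent
In this section $\Lambda\leq\ZZ^r$ is a subgroup such that $E=K^\Lambda$ is algebraically closed in $K$, and $\U$ is an ultrafilter on $\Lambda$.
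``Almost all $n$'' refers to $\U$.

\subsection{The limit automorphism}
For a subfield $F\subseteq K$ let $\up F$ be its ultrapower with respect to $\U$.
We need two standard facts: $\up F/F$ is regular, and $K$ is linearly disjoint from $\up F$ over $F$.
Set $C:=\up E$.
For $E\subseteq F\subseteq K$, the second fact implies that $KC$ and $\up F$ are linearly disjoint over $FC$, so
\begin{equation}
\label{cap}
KC\cap\up F=FC.
\end{equation}
One should think of $KC$ as consisting of the sequences of rational functions that have bounded degree over $E$.

The group $\ZZ^r$ acts coordinatewise on $\up K$, preserving $K$ and $C$.
This action commutes with the automorphism
$$\gamma:\up K\to\up K,\qquad (x_n)_{n\in\Lambda}\mapsto(\sigma^nx_n)_{n\in\Lambda}.$$
Note that $\gamma$ fixes $C$ pointwise, and that $\gamma(\up F)=\up F$ whenever $F$ is stable.

\begin{lemma}
\label{subspace}
Let $F\supseteq E$ be stable, and let $P$ be a finite dimensional $F$-vector space with a semilinear action of $\Lambda$.
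Then every $\Lambda$-stable $\up F$-subspace of $P\otimes_F\up F$ is defined over $FC$.
\end{lemma}

\begin{proof}
Using Pl\"ucker coordinates, we may assume that the subspace is a line.
It is then an ultraproduct of lines $\ell_n\subseteq P$.
Since $\Lambda$ is finitely generated, almost all $\ell_n$ are $\Lambda$-stable.
Now $P$ has finite length as a module over the skew group ring of $\Lambda$ over $F$, so its simple submodules have only finitely many isomorphism types.
Hence almost all $\ell_n$ are isomorphic.
This means that there are $c_\lambda\in F^\times$ such that almost every $\ell_n$ is spanned by an element of the $E$-vector space
$$P_c:=\{v\in P:\lambda\cdot v=c_\lambda v\text{ for all }\lambda\in\Lambda\}.$$
The $F$-linear relations among finitely many elements of $P_c$ form a $\Lambda$-stable space, which is therefore defined over $E$.
So $P_c$ has a finite $E$-basis $v_1,\dots,v_s$, and our line is spanned by a $C$-linear combination of the $v_j$.
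\end{proof}

\subsection{Relations come from bounded functions}
For $F\supseteq E$ stable and $\epsilon=\pm1$, let
$$F^{(\epsilon)}:=\{b\in F:\gamma^\epsilon(b)\in FC\}.$$
This is again a stable field containing $E$.

\begin{proposition}
\label{key}
The kernel of the ring homomorphism
$$F\otimes_EF\to\up F,\qquad a\otimes b\mapsto a\,\gamma^\epsilon(b),$$
is generated by its intersection with $F^{(\epsilon)}\otimes_EF^{(\epsilon)}$.
\end{proposition}

\begin{proof}
Write $L=\up F$ and $M=\gamma^\epsilon(F)$, and let $\mathfrak q$ be the kernel of the multiplication map $F\otimes_EM\to L$.
Let $\mathcal R=F\otimes_EL$.
The extension $L/M$ is regular, being the image of $L/F$ under $\gamma^\epsilon$.
So $\mathfrak Q:=\mathfrak q\otimes_ML$ is a prime ideal of $\mathcal R$.
It lies in the kernel $\mathfrak m$ of the multiplication map $\mathcal R\to L$.
Both ideals are stable under the diagonal action of $\Lambda$.

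We claim that
\begin{equation}
\label{krull}
\bigcap_{m\geq1}(\mathfrak Q+\mathfrak m^m)=\mathfrak Q.
\end{equation}
By Lemma~\ref{stable}, $F$ is an increasing union of fields $F_j$, finitely generated over $E$, with $F/F_j$ separable algebraic.
The rings $\mathcal R_j=F_j\otimes_EL$ are noetherian.
Let $\mathfrak m_j$ and $\mathfrak Q_j$ be the contractions of $\mathfrak m$ and $\mathfrak Q$ to $\mathcal R_j$.
The maps $\mathcal R_j\to\mathcal R_{j+1}$ are \'etale and $\mathcal R_j/\mathfrak m_j=L$, so $\mathcal R_j/\mathfrak m_j^m=\mathcal R/\mathfrak m^m$ for all $j$ and $m$.
Thus all these rings have the same noetherian completion $\widehat{\mathcal R}$, and $\mathfrak Q\widehat{\mathcal R}=\mathfrak Q_j\widehat{\mathcal R}$ for large $j$.
An element of the left side of~\eqref{krull} therefore lies in $\bigcap_m(\mathfrak Q_j+\mathfrak m_j^m)$ for some large $j$.
By Krull's intersection theorem in the domain $\mathcal R_j/\mathfrak Q_j$, it lies in $\mathfrak Q_j$.
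This proves the claim.

Let $I$ be the kernel of the multiplication map $F\otimes_EF\to F$, and view $P_m=(F\otimes_EF)/I^m$ as an $F$-vector space through the second factor.
It is finite dimensional, because $I/I^2=\Omega_{F/E}$ is, and $\mathcal R/\mathfrak m^m=P_m\otimes_FL$.
By Lemma~\ref{subspace}, the image $J_m$ of $\mathfrak Q$ in $P_m\otimes_FL$ is defined over $FC$.

Now fix $a_1,\dots,a_s\in F$, and consider
$$N:=\Big\{(c_1,\dots,c_s)\in L^s:\sum_ja_j\otimes c_j\in\mathfrak Q\Big\}.$$
This subspace is defined over $M$, by the definition of $\mathfrak Q$.
On the other hand, by~\eqref{krull} and finite dimensionality, for large $m$ it is the preimage of $J_m$ under a linear map $L^s\to P_m\otimes_FL$ defined over $F$.
So it is also defined over $FC$.
Hence $N$ is defined over $M\cap FC=\gamma^\epsilon(F^{(\epsilon)})$.
It follows that the kernel in the statement is generated by those of its elements that lie in $F\otimes_EF^{(\epsilon)}$.

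Write such an element as $\sum_i(u_i\otimes1)t_i$, with $t_i\in F^{(\epsilon)}\otimes_EF^{(\epsilon)}$ and with the $u_i\in F$ linearly independent over $F^{(\epsilon)}$.
As $F^{(\epsilon)}$ is stable, the images of the $t_i$ lie in the ultrapower of $F^{(\epsilon)}$.
The $u_i$ remain linearly independent over that field.
So each $t_i$ is in the kernel.
\end{proof}

For $n\in\Lambda$ let $\ev_n:K\otimes_EK\to K$ be the homomorphism $a\otimes b\mapsto a\,\sigma^n(b)$, and let
$$\mathfrak p:=\{t\in K\otimes_EK:\ev_n(t)=0\text{ for almost all }n\}.$$

\begin{corollary}
\label{B}
There is a stable field $B\supseteq E$ such that $\gamma(BC)=BC$ and $\mathfrak p$ is generated by $\mathfrak p\cap(B\otimes_EB)$.
\end{corollary}

\begin{proof}
Let $F=K^{(1)}$ and $B=F^{(-1)}$.
By Proposition~\ref{key}, $\mathfrak p$ is generated by its intersection with $F\otimes_EF$.
The relations $\sum a_j\gamma(b_j)=0$ and $\sum b_j\gamma^{-1}(a_j)=0$ are equivalent.
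So Proposition~\ref{key}, applied to $F$ with $\epsilon=-1$, shows that $\mathfrak p$ is generated by its intersection with $B\otimes_EB$.
Finally, $\gamma^{\pm1}(B)\subseteq KC\cap\up B=BC$ by~\eqref{cap}.
\end{proof}

\subsection{The group}
So far $\U$ has been arbitrary.
We now ask that it not concentrate on a coset of smaller rank.

\begin{proposition}
\label{group}
Suppose $\U$ contains no coset of a subgroup of infinite index in $\Lambda$, and let $B$ be as in Corollary~\ref{B}.
Then $F:=B\cap K_0$ gives a translational factor, in the sense of Definition~\ref{defn:factor}, for some finite index subgroup of $\Lambda$.
\end{proposition}

\begin{proof}
The hypothesis says that $U-U$ generates a finite index subgroup of $\Lambda$ for every $U\in\U$.
Let $B_0=FE$.
By Lemma~\ref{stable}, $B_0$ is finitely generated over $E$, and $B=\bigcup_j\tau^{-j}B_0$ is separable algebraic over it.

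Applying $\gamma^{\pm1}$ to generators of $B_0$, we find $j$ with $\gamma^{\pm1}(B_0)\subseteq(\tau^{-j}B_0)C$.
Then $\sigma^{\pm n}B_0\subseteq\tau^{-j}B_0$ for almost all $n$, that is,
$$\tau^jB_0\subseteq\sigma^nB_0\subseteq\tau^{-j}B_0.$$
A finite separable extension has finitely many intermediate fields, so $\sigma^nB_0$ is the same field for almost all $n$.
Hence $\Lambda_1:=\{n\in\Lambda:\sigma^nB_0=B_0\}$ has a coset $a+\Lambda_1$ in $\U$, and has finite index in $\Lambda$.

The automorphism $\sigma^{-a}\gamma$ preserves both $BC$ and $\up{B_0}$.
By~\eqref{cap} it restricts to a $C$-automorphism of $B_0C$.
Write $B_0=E(Y)$ with $Y$ projective and geometrically integral, as Lemma~\ref{fixed} allows.
Then $B_0C=C(Y)$, and we have obtained a birational self-map of $Y_C$.
Spread it out to an algebraic family $(\psi_t)$ over $T=\operatorname{Spec}\mathcal O$, where $\mathcal O\subseteq C$ is a finitely generated $E$-algebra.
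Since $C/E$ is regular, $T$ is geometrically integral.

By \L o\'s's theorem, the inclusion $\mathcal O\subseteq\up E$ is represented by points $t_n\in T(E)$, and $\psi_{t_n}^*=\sigma^{n-a}$ on $B_0$ for all $n$ in some $U\in\U$.
The set $S=\{t_n:n\in U\}$ is Zariski dense in $T$, since a function vanishing on it is zero in $\up E$.
By Lemma~\ref{fixed} the group generated by $U-U$ has fixed field $E$ in $B_0$.
By Lemma~\ref{artin} its graphs are therefore dense in $Y\times Y$.
Both density statements persist over $\overline E$.
Now apply Proposition~\ref{recognise} to the image of $\Lambda_1$ in $\bir(Y_{\overline E})$.
The finite index subgroup it provides still has fixed field $E$ in $K$.
\end{proof}

\bigskip
\section{The proof}
\label{sect:proof}

\noindent
The formula $\ev_n(a\otimes b)=a\,\sigma^n(b)$ makes sense on $K\otimes_kK$ for every $n\in\ZZ^r$.
For a finite set $\Sigma\subseteq K\otimes_kK$ let
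$$Z(\Sigma):=\{n\in\ZZ^r:\ev_n(t)=0\text{ for all }t\in\Sigma\}.$$

\begin{proposition}
\label{zeros}
$Z(\Sigma)$ is a finite union of translational sets.
\end{proposition}

\begin{proof}
Suppose not.
Then there is an ultrafilter $\U$ on $\ZZ^r$ that contains $Z(\Sigma)$ but contains no translational subset of $Z(\Sigma)$.
Let $\Lambda$ be a subgroup of least rank having a coset in $\U$.
Each finite index subgroup of $\Lambda$ also has a coset in $\U$, so by Lemma~\ref{fixed} we may assume that $E=K^\Lambda$ is algebraically closed in $K$.
Since $Z(\Sigma)-a=Z((1\otimes\sigma^a)\Sigma)$, we may translate and assume $\Lambda\in\U$.
We are now in the setting of Section~\ref{sect:bf}, and the hypothesis of Proposition~\ref{group} holds by minimality of the rank.

The image of $\Sigma$ in $K\otimes_EK$ lies in $\mathfrak p$.
By Corollary~\ref{B}, it lies in the ideal generated by some $s_1,\dots,s_q\in\mathfrak p\cap(B\otimes_EB)$.
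Let $\rho:\Lambda'\to A(\overline E)$ be the translational factor given by Proposition~\ref{group}, so that $B_0\otimes_E\overline E=\overline E(A)$ where $B_0=(B\cap K_0)E$.
Choose $a\in\Lambda$ with $a+\Lambda'\in\U$.
The set
$$Z':=\{n\in a+\Lambda':\ev_n(s_1)=\cdots=\ev_n(s_q)=0\}$$
belongs to $\U$ and is contained in $Z(\Sigma)$.
We obtain a contradiction by showing that it is translational.

For large $j$ the tensors $s_i':=(\tau^j\otimes\tau^j\sigma^a)(s_i)$ lie in $B_0\otimes_EB_0$.
They are well defined because $\sigma^a$ fixes $E$, and they satisfy $\ev_n(s_i')=\tau^j\ev_{a+n}(s_i)$.
Regard them as regular functions on $A^\circ\times A^\circ$ for some dense open $A^\circ\subseteq A$.
For $n\in\Lambda'$, the element $\ev_n(s_i')$ is the rational function $x\mapsto s_i'(x,x+\rho(n))$.
So $Z'=a+\rho^{-1}(W)$, where $W$ is the complement of
$$\{y-x: (x,y)\in A^\circ\times A^\circ\text{ and }s_i'(x,y)\neq0\text{ for some }i\}.$$
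The difference map $A\times A\to A$ is open, so $W$ is closed.
\end{proof}

\begin{theorem}
\label{thm:main}
Suppose $\alpha\in X(\Omega)$ is generic.
For every closed $V\subseteq X_\Omega$, the set $R(\alpha,V)$ is the intersection of $\NN^r$ with a finite union of translational sets.
Conversely, given a translational factor $\rho:\Lambda\to A(\overline E)$, a closed $W\subseteq A$ and $a\in\ZZ^r$, there is a closed $V\subseteq X_\Omega$ with
$$R(\alpha,V)\cap(a+\Lambda)=\NN^r\cap\big(a+\rho^{-1}(W)\big).$$
\end{theorem}

\begin{proof}
All points of the orbit are generic, so we may replace $X$ by an affine open subset.
Identify $K_0$ with $k(\alpha)\subseteq\Omega$, and extend this to an embedding of $K$ in $\Omega$.
Then $b(\phi^n(\alpha))=\sigma^n(b)$ for $b\in k[X]$ and $n\in\NN^r$.

Let $h\in\Omega\otimes_kk[X]$ be one of finitely many equations for $V$.
Write $h=\sum_l\omega_lt_l$, with $t_l\in K_0\otimes_kk[X]$ and the $\omega_l\in\Omega$ linearly independent over $K_0$.
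Then $h(\phi^n(\alpha))=\sum_l\omega_l\ev_n(t_l)$ vanishes if and only if every $\ev_n(t_l)$ does.
So $R(\alpha,V)=\NN^r\cap Z(\Sigma)$ for a finite set $\Sigma$, and Proposition~\ref{zeros} applies.

For the converse, let $F$ be as in Definition~\ref{defn:factor}.
Take equations for $\{(x,y):y-x\in W\}$ on the square of an affine open subset of $A$, and expand them in a basis of $\overline E$ over $E$.
This gives finitely many $s_i\in FE\otimes_EFE$ such that, for $n\in\Lambda$, all $\ev_n(s_i)$ vanish exactly when $\rho(n)\in W$.
After multiplying by units of $K\otimes_EK$ to clear denominators in the second factor, we can lift the $s_i$ to elements $t_i\in K\otimes_kk[X]$.
Since $\ev_n((\sigma^a\otimes1)t_i)=\sigma^a\ev_{n-a}(t_i)$, the common zero set $V$ of the $(\sigma^a\otimes1)t_i$ is as required.
\end{proof}

For the corollaries we use the product formula for dynamical degrees~\cite{dn,dang,truong}.
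If $\pi:X\dto X'$ is dominant and $\pi\circ f=f'\circ\pi$, it says that
$$\lambda_i(f)=\max_j\ \lambda_j(f')\,\lambda_{i-j}(f|\pi),$$
where the relative degrees $\lambda_j(f|\pi)$ measure the growth of the maps induced by the iterates of $f$ on geometric generic fibres.
Let $\nu(f)+1$ be the number of indices at which $\lambda_i(f)$ is maximal, and define $\nu(f|\pi)$ likewise.
The formula gives
\begin{equation}
\label{nu}
\nu(f)\geq\nu(f')+\nu(f|\pi).
\end{equation}
By log-concavity, $\nu(f)$ is the number of $i$ with $\lambda_i(f)=\lambda_{i-1}(f)$.
It is zero exactly when $f$ is cohomologically hyperbolic.

\begin{corollary}
\label{hyperbolic}
Suppose $\operatorname{char}k=0$ and $\phi^m$ is cohomologically hyperbolic for some $m\in\NN^r$.
Then in every translational factor the group $A$ is semiabelian.
Consequently, for generic $\alpha$, every $R(\alpha,V)$ is the intersection of $\NN^r$ with a finite union of cosets of subgroups of $\ZZ^r$.
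\end{corollary}

\begin{proof}
In characteristic zero, a closed subset of a semiabelian variety meets a finitely generated subgroup in a finite union of cosets~\cite{faltings,vojta}.
So the second assertion follows from the first and Theorem~\ref{thm:main}.

Let $\Lambda,E,F,A,\rho$ be as in Definition~\ref{defn:factor}, and let $N\cong\mathbb G_a^e$ be the maximal vector subgroup of $A$.
We must show that $e=0$.

Suppose $\beta$ is an endomorphism of the field $\overline E(A)$ which restricts to an automorphism of $\overline E$ and commutes with $\Lambda$.
It corresponds to a dominant rational map $g:A\dto A^\beta$ to the conjugate group, satisfying
$g(x+\rho(n))=g(x)+\beta(\rho(n))$ for $n\in\Lambda$.
As $\rho(\Lambda)$ is dense, $g$ is defined everywhere and $g-g(0)$ is a homomorphism, hence an isogeny.
This isogeny maps $N$ linearly onto $N^\beta$.
In particular $\beta$ preserves the field $\overline E(A)^N$ of $N$-invariants.
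Moreover, the $N$-torsor $A\to A/N$ is generically trivial, so
$$\overline E(A)=\overline E(A)^N(u_1,\dots,u_e),$$
with $N$ acting on $u=(u_1,\dots,u_e)$ by addition.
It follows that $\beta(u)=Qu+v$, where $Q\in\operatorname{GL}_e(\overline E)$ and $v$ has $N$-invariant entries.

Taking $\beta\in\operatorname{Gal}(\overline E/E)$, Galois descent gives $\overline E(A)^N=D\otimes_E\overline E$ for a field $D$ that is algebraically closed in $FE$.
Taking for $\beta$ an extension of $\sigma_i$ gives $\sigma_iD\subseteq D$.
Let $D_0=D\cap F$.
Any finite subset of $D$ is sent into $D_0$ by a power of $\tau$, so $D$ is algebraic over $D_0$.
Hence the geometric generic fibre of the fibration defined by $D_0\subseteq F$ has function field $\overline{D_0}(u_1,\dots,u_e)$.
The iterates of $\sigma^m$ act on $u$ by affine substitutions, so all $e+1$ relative dynamical degrees of this fibration equal $1$.
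Applying~\eqref{nu} to $D_0\subseteq F$ and then to $F\subseteq K_0$, we get $e\leq\nu(\phi^m)=0$.
\end{proof}

\begin{corollary}
\label{rankone}
Suppose $r=1$, the map $\phi$ has no nonconstant invariant rational function, and $\nu(\phi)\leq1$.
If $\alpha$ is generic and $V\neq X_\Omega$ then $R(\alpha,V)$ is finite.
\end{corollary}

\begin{proof}
As in the proof of Theorem~\ref{thm:main}, we have $R(\alpha,V)\subseteq Z(\{t\})$ for some nonzero $t\in K\otimes_kK$.
Suppose $Z(\{t\})$ is infinite.
By Proposition~\ref{zeros} it contains an infinite translational set $a+\rho^{-1}(W)$, where $\rho$ is defined on $m\ZZ$ for some $m\geq1$.

An element of $K$ fixed by $\ZZ$ lies in $K_0$, and hence in $k$.
So the fixed field of $m\ZZ$, being algebraic over $k$, is $k$.
Thus $\phi^m$ has a translation of $A$ as an equivariant image.
All dynamical degrees of a translation equal $1$, so~\eqref{nu} gives $\dim A\leq\nu(\phi^m)=\nu(\phi)\leq1$.
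If $\dim A=1$ then $\rho$ is injective.
In either case $\rho^{-1}(W)$ can be infinite only if $W=A$.
But then $\ev_n((1\otimes\sigma^a)t)=0$ for all $n\in m\ZZ$, which contradicts Lemma~\ref{artin}.
\end{proof}

\end{document}
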